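\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{emp}[theorem]{}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\MGL}{\operatorname{MGL}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\LL}{\mathbb L}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\Y}{\mathcal Y}
\newcommand{\m}{\mathfrak m}

\begin{document}

\begin{abstract}
Let $K$ be a $p$-adic field or, more generally, an $n$-dimensional local field whose last residue field is finite of characteristic $p$. Let $\ell\neq p$ be prime. We determine all the linear congruences satisfied by the Chern numbers of the smooth projective varieties over $K$ whose index is divisible by $\ell$: the cobordism classes of these varieties generate exactly the Landweber ideal $(\ell,v_1,\dots,v_n)$ of the Lazard ring.

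This follows from a transfer theorem for Henselian discrete valuation fields, which applies to norm groups in Milnor $K$-theory of any degree. As an application, we prove the conjecture of Kato and Kuzumaki away from $p$ for all higher local fields, with an optimal bound on the number of variables.

\medskip
\noindent{\tiny KEYWORDS.} Index of a variety, $0$-cycles, Chern numbers, algebraic cobordism, Landweber ideal, higher local field, Milnor $K$-theory.

\medskip
\noindent{\tiny MATHEMATICS SUBJECT CLASSIFICATION: 14C25, 14G20, 14F42, 11E76, 19D45}
\end{abstract}

\title[The index and the cobordism class]{The index and the cobordism class of a variety over a local field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $X$ be a smooth projective variety over a field $K$. Its \emph{index} $\delta(X/K)$ is the positive generator of the group of degrees of $0$-cycles on $X$, so it divides every Chern number of $X$. The Chern numbers are the coordinates of the \emph{cobordism class} $[X]$, an element of the Lazard ring $\LL$. Fix a prime $\ell$. The classes whose Chern numbers are all divisible by $\ell$ form an ideal $(v_0,v_1,v_2,\dots)$ of $\LL$, where $v_0=\ell$ and $v_j$ has dimension $\ell^j-1$. It is the union of the strictly increasing chain of \emph{Landweber ideals} $I_j:=(v_0,\dots,v_{j-1})$.

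Over special fields, the index imposes much stronger conditions. Esnault, Levine and Wittenberg asked whether $[X]$ is divisible in $\LL$ by $\delta(X/K)$ when $K$ is a Henselian discrete valuation field with algebraically closed residue field. They proved that it is, away from the residue characteristic (\cite{ELW}, \S 5). Over a $p$-adic field, a conic without rational points shows that this divisibility fails, and the problem remains of finding which classes can occur. We solve this problem for all higher local fields, at every prime other than the residue characteristic.

Let $K$ be an $n$-local field with $n\ge1$, and let $K_0$ be its last residue field (\ref{def-local}). Set $h:=n+1$ if $K_0$ is finite, and $h:=n$ if $K_0$ is algebraically closed. Thus $h=2$ for a $p$-adic field. For a projective $K$-scheme $Z$, let $N_q(Z/K)$ be the subgroup of the Milnor group $M_q(K):=K^M_q(K)/\ell$ generated by the norms from the closed points of $Z$.

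\medskip
\noindent{\bf Theorem \ref{main}.} {\em Let $K$ be as above, and let $\ell$ be invertible in $K_0$.
\begin{enumerate}[\rm (a)]
\item The classes of the smooth projective $K$-varieties whose index is divisible by $\ell$ generate the subgroup $I_h$ of $\LL$.
\item More generally, for $0\le q\le h$, the classes of the smooth projective $K$-varieties $X$ with $N_q(X/K)\ne M_q(K)$ generate the subgroup $I_{h-q}$.
\end{enumerate}}

\medskip
For instance, over a $p$-adic field with $p$ odd, every smooth projective threefold with $c_1^3\not\equiv c_3 \pmod 4$ has a closed point of odd degree (\ref{threefolds}). This is false over some other fields of cohomological dimension $2$.

When $h=1$, the inclusion in $I_h$ is contained in the theorem of \cite{ELW} recalled above. Part (a) is an arithmetic counterpart of a classical theorem on transformation groups: the manifolds on which an abelian $\ell$-group of rank $h$ acts without fixed points generate $I_h$. That theorem goes back to Conner and Floyd \cite{CF} and tom Dieck \cite{tD}, and was proved for algebraic varieties by Haution \cite{Hau}. We compare the two statements in \ref{actions}.

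We prove Theorem \ref{main} one valuation at a time. To a projective scheme $Z$ over a field $F$ is attached an ideal $J(Z/F)$ of $\Lambda:=\LL\otimes\ZZ_{(\ell)}$, generated by the classes of the smooth projective varieties which map to $Z$ (\ref{def-J}). Say that $F$ \emph{has property $L_i^q$} if $N_q(Z/F)=M_q(F)$ whenever $J(Z/F)\not\subseteq I_i\Lambda$.

\medskip
\noindent{\bf Theorem \ref{transfer}.} {\em Let $K$ be the field of fractions of an excellent Henselian discrete valuation ring whose residue field $k$ has characteristic different from $\ell$. If $k$ has properties $L_{i-1}^q$ and $L_i^{q-1}$, then $K$ has property $L_i^q$.}

\medskip
The case $i=1$ is a variant modulo $\ell$ of a theorem of Wittenberg (\cite{Wit}, Th\'eor\`eme 4.2), which is stated in terms of Euler characteristics of coherent sheaves. As in \cite{ELW} and \cite{Wit}, we use Gabber's alterations to reduce to a regular model. For $i\ge2$, Euler characteristics no longer suffice, and we compute the class of the generic fiber using the formal group law of $\LL$ (Theorem \ref{shift}).

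Kato and Kuzumaki \cite{KK} say that a field has property $C_i^q$ if, over each of its finite extensions, the norms from the closed points of any hypersurface of degree $d$ in $\PP^N$ with $d^i\le N$ generate $K^M_q$. For the fields considered here, their conjecture is that $C_i^q$ holds if and only if $i+q\ge h$. Write $d_\ell$ for the largest power of $\ell$ which divides $d$.

\medskip
\noindent{\bf Theorem \ref{forms} and Corollary \ref{KK}.} {\em Let $K$ and $\ell$ be as in Theorem {\rm\ref{main}}, and let $i+q\ge h$. Let $Z\subseteq\PP^N_K$ be defined by forms of degrees $d_1,\dots,d_r$ with $\sum_j (d_j)_\ell^{\,i}\le N$. Then $N_q(Z/K)=M_q(K)$. The conjecture of Kato and Kuzumaki holds for $K$ at every prime invertible in $K_0$.}

\medskip
At such primes, the conjecture was known for hypersurfaces of prime degree (\cite{KK}, Theorem 1), and for $i=1$ (\cite{Wit}, 4.2 and 4.7). In equal characteristic, it was proved for all $i$ and $q$ by Gambardella and Kartas \cite{GK}, using the model theory of tame fields. The case of systems of quadrics over $p$-adic fields, with $q=0$, is due to Heath-Brown \cite{HB} and Leep \cite{Leep}.

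We do not settle the case where $\ell$ is the characteristic of $K_0$. Over a local field, we obtain the inclusion in $I_2$ at that prime only for varieties which have a regular model with normal crossings (\ref{at-p}).

\tableofcontents

\section{Cobordism classes}\label{sec-classes}

In this section, $\ell$ is any prime and $F$ is any field. Varieties are not assumed to be geometrically connected.

\begin{emp}\label{lazard}
Let $B:=\ZZ[b_1,b_2,\dots]$, with $b_j$ in degree $j$. Let
$$\beta(x):=x+b_1x^2+b_2x^3+\cdots,$$
and let $\lambda(x)$ be its inverse under composition. The coefficients of the formal group law $x\oplus y:=\beta(\lambda(x)+\lambda(y))$ generate a graded subring $\LL$ of $B$, the \emph{Lazard ring}. For $d\in\ZZ$, let $[d](x):=\beta(d\lambda(x))\in\LL[[x]]$.

Let $v_j$ be the coefficient of $x^{\ell^j}$ in $[\ell](x)$. Let $I_j:=(v_0,\dots,v_{j-1})$, so that $I_0=(0)$ and $I_1=(\ell)$. We use the following standard facts (\cite{Lan}; \cite{Rav}, Appendix A2).
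\begin{enumerate}
\item The ring $\LL/I_j$ is a domain, and $v_j\notin I_j$.
\item Modulo $I_j$, the series $[\ell](x)$ begins with the term $v_jx^{\ell^j}$.
\end{enumerate}
Since $[dd']=[d]\circ[d']$, they imply:
\begin{enumerate}
\item[(3)] For $d\ge1$, the image of $[d](x)$ in $(\LL/I_j)[[x]]$ has order exactly $(d_\ell)^j$.
\end{enumerate}
Let $\Lambda:=\LL\otimes\ZZ_{(\ell)}$. It follows from (1) that $I_j\Lambda\cap\LL=I_j$.
\end{emp}

\begin{emp}\label{integrals}
For a vector bundle $E$ with Chern roots $t_1,\dots,t_r$, let $P(E):=\prod_j\beta(t_j)/t_j$. This class is multiplicative and invertible, so it is defined for virtual bundles. For a line bundle $\cL$, let $\xi(\cL):=\beta(c_1(\cL))$. Then $\xi(\cL\otimes\cL')=\xi(\cL)\oplus\xi(\cL')$.

Let $X/F$ be smooth and projective. For $\alpha\in\CH(X)\otimes B$, set
$$\int_X\alpha:=\deg_F\big(\alpha\cdot P(T_X)^{-1}\big)\in B,\qquad [X]=[X/F]:=\int_X1.$$
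The classes $[X]$ lie in $\LL$ and generate it as a group, whatever the field $F$ (\cite{Mer02}, Theorem 8.2). They are invariant under extension of the base field, and $[X\times X']=[X][X']$. If $D\subset X$ is a smooth divisor, then the exact sequence of the normal bundle gives
\begin{equation}\label{divisor}
\int_X\xi(\cO(D))\,\alpha=\int_D\alpha|_D.
\end{equation}
\end{emp}

\begin{lemma}\label{in-L}
Let $\cL_1,\dots,\cL_s$ be line bundles on $X$. Then $\int_X\xi(\cL_1)\cdots\xi(\cL_s)\in\LL$.
\end{lemma}

\begin{proof}
We may assume that $F$ is algebraically closed. If every $\cL_j$ is very ample, then by Bertini's Theorem and (\ref{divisor}) the integral is the class of a smooth, possibly empty, subvariety of $X$. In general, write $\cL_j=\mathcal A_j\otimes\mathcal B_j^{-1}$ with $\mathcal A_j$ and $\mathcal B_j$ very ample. Then $\xi(\cL_j)$ is a polynomial in $\xi(\mathcal A_j)$ and $\xi(\mathcal B_j)$ with coefficients in $\LL$.
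\end{proof}

We denote by $H(X/F)$ the ideal of $\LL$ generated by all these integrals, with $s\ge0$.

\begin{emp}\label{finite-fields}
Suppose that $F$ is finite and that $\ell$ divides $\delta(X/F)$. \emph{Then $H(X/F)\subseteq I_1$.} Indeed, we may assume that $X$ is connected. It is then geometrically integral over $F':=H^0(X,\cO_X)$, so that $\delta(X/F')=1$ by the Lang--Weil estimates \cite{LW}. Hence $\ell$ divides $[F':F]$, and $H(X/F)=[F':F]\,H(X/F')$.
\end{emp}

\section{The cobordism ideal of a projective scheme}\label{sec-ideal}

In this section, all fields have characteristic different from $\ell$. The ideal $J(Z/F)$ and the degree formula \ref{degree-formula} come from the work of Rost and of Levine and Morel in characteristic $0$ (\cite{LM}, 4.4). We include the proof, since we need these results over imperfect fields.

\begin{emp}\label{MGL}
Let $F$ be perfect. For a quasi-projective $F$-scheme $Z$, let
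$$\Omega(Z):=\bigoplus_j\MGL'_{2j,j}(Z)\otimes\ZZ_{(\ell)},$$
where $\MGL'$ is the Borel--Moore homology theory attached to Voevodsky's algebraic cobordism \cite{Lev}. This $\Lambda$-module depends only on $Z_{\mathrm{red}}$. We use the following properties.
\begin{enumerate}
\item It has push-forwards for projective morphisms, compatible with restriction to open subsets. For $Z'\subseteq Z$ closed, the sequence
$$\Omega(Z')\to\Omega(Z)\to\Omega(Z\setminus Z')$$
is exact.
\item If $W$ is smooth, then $\Omega(W)$ is the ring $\MGL^{2*,*}(W)\otimes\ZZ_{(\ell)}$, in which line bundles have first Chern classes $c_1^\Omega$. If $Z\subseteq W$ is closed, then $\Omega(Z)$ is the corresponding cohomology with supports in $Z$. In particular, the product of classes with supports in $Z$ and in $Z'$ has support in $Z\cap Z'$.
\item For every field $E\supseteq F$, the natural map $\Lambda\to\MGL^{2*,*}(E)\otimes\ZZ_{(\ell)}$ is bijective (\cite{Hoy}, \S 8). So $\Omega(\Spec F)=\Lambda$. Moreover, for $V$ integral, $\varinjlim_U\Omega(U)=\Lambda\cdot1$, where $U$ runs through the smooth dense open subsets of $V$.
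\item For $W$ smooth, there is a natural homomorphism of $\Lambda$-algebras $\theta:\Omega(W)\to\CH(W)\otimes B\otimes\ZZ_{(\ell)}$ with $\theta(c_1^\Omega(\cL))=\xi(\cL)$. For a projective morphism $f:W'\to W$ of smooth schemes, it satisfies
$$\theta(f_*\alpha)\,P(T_W)^{-1}=f_*\big(\theta(\alpha)\,P(T_{W'})^{-1}\big).$$
\end{enumerate}
For (1) and (2), see \cite{Lev}. Property (4) is the universal property of $\MGL$ \cite{PPR}, applied to the orientation $\xi$, together with the Riemann--Roch theorem of \cite{Pan}. It shows that for $W$ smooth and projective, the push-forward of $\alpha\in\Omega(W)$ to $\Lambda$ is $\int_W\theta(\alpha)$.
\end{emp}

\begin{definition}\label{def-J}
Let $F$ be a field with perfect closure $F^\perf$, and let $Z$ be a projective $F$-scheme. Write $Z^\flat:=(Z\times_FF^\perf)_{\mathrm{red}}$. Let $J(Z/F)$ be the ideal of $\Lambda$ generated by the classes $[W/F^\perf]$, where $W$ is smooth and projective over $F^\perf$ and admits an $F^\perf$-morphism to $Z^\flat$.
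\end{definition}

The integral closed subschemes of $Z^\flat$ are the schemes $V^\flat$, with $V$ integral and closed in $Z$. By a theorem of Gabber (\cite{ILO}, Introduction, Th\'eor\`eme 3 (1)), there exists for each $V$ a smooth projective integral $F^\perf$-scheme $Y_V$, with a generically finite surjective morphism $Y_V\to V^\flat$ of degree prime to $\ell$.

\begin{proposition}[Degree formula]\label{degree-formula}
The ideal $J(Z/F)$ is the image of $\Omega(Z^\flat)\to\Lambda$. For any choice of the schemes $Y_V$, it is generated by the classes $[Y_V/F^\perf]$.
\end{proposition}

\begin{proof}
We may assume that $F$ is perfect. The ideal $J(Z/F)$ contains the classes $[Y_V]$, and is contained in the image of $\Omega(Z)$ by \ref{MGL} (4). So it suffices to show that $\Omega(Z)$ is equal to the submodule $\Omega'$ generated by the push-forwards of the elements $1\in\Omega(Y_V)$.

We show by Noetherian induction that $\Omega(Z')$ maps into $\Omega'$ for every reduced closed subscheme $Z'$ of $Z$. Let $\alpha\in\Omega(Z')$, and let $V$ be an irreducible component of $Z'$. Let $\gamma\in\Omega(Z')$ be the push-forward of $1\in\Omega(Y_V)$, and let $m$ be the degree of $Y_V\to V$. By \ref{MGL} (3), there is a smooth dense open subset $U$ of $V$, open in $Z'$, such that $\alpha|_U=a\cdot1$ and $\gamma|_U=c\cdot1$ with $a,c\in\Lambda$. The component in $\CH^0(U)$ of the formula in \ref{MGL} (4) gives $c=m$, which is a unit of $\Lambda$. Hence $\alpha-am^{-1}\gamma$ vanishes on $U$, and so comes from $\Omega(Z'\setminus U)$. The induction hypothesis concludes the proof.
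\end{proof}

\begin{corollary}\label{H-in-J}
Let $F'/F$ be a finite extension of degree prime to $\ell$, and let $X/F'$ be smooth and projective. Then $H(X/F')\subseteq J(X/F)$.
\end{corollary}

\begin{proof}
The generators of $H(X/F')$ are push-forwards of products of classes $c_1^\Omega(\cL)$. Hence $H(X/F')\subseteq J(X/F')$. The extension $F'^{\perf}/F^\perf$ is finite and separable, and its degree $m$ is prime to $\ell$. A smooth projective $F'^{\perf}$-scheme $W$ which maps to $X$ is therefore also smooth and projective over $F^\perf$, with $[W/F^\perf]=m[W/F'^{\perf}]$. Thus $J(X/F')\subseteq J(X/F)$.
\end{proof}

Our next proposition makes no assumption on the dimension or on the singularities of $Z$.

\begin{proposition}\label{J-forms}
Let $Z\subseteq\PP^N_F$ be defined by forms $f_1,\dots,f_r$ of positive degrees $d_1,\dots,d_r$. If $\sum_j(d_j)_\ell^{\,i}\le N$, then $J(Z/F)\not\subseteq I_i\Lambda$.
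\end{proposition}

\begin{proof}
We may assume that $F$ is perfect. Let $D:=\sum_j(d_j)_\ell^{\,i}$. The class $c_1^\Omega(\cO(d_j))$ vanishes on the complement of $V(f_j)$, where $\cO(d_j)$ is trivial. By \ref{MGL} (1) and (2), the product $c_1^\Omega(\cO(1))^{N-D}\prod_jc_1^\Omega(\cO(d_j))$ comes from $\Omega(Z)$. Hence $J(Z/F)$ contains
$$a:=\int_{\PP^N}x^{N-D}\prod_j[d_j](x),\qquad\text{where } x:=\xi(\cO(1)).$$
By \ref{lazard} (1) and (3), the power series under the integral begins, modulo $I_i$, with a term $cx^N$ where $c\in\LL\setminus I_i$. By (\ref{divisor}), $\int_{\PP^N}x^m=[\PP^{N-m}]\in\LL$ for $m\le N$, and this integral is $0$ for $m>N$. So $a\equiv c\pmod{I_i}$.
\end{proof}

\section{The class of the generic fiber}\label{sec-fiber}

Let $\cO_K$ be a discrete valuation ring with field of fractions $K$, uniformizer $\pi$, and residue field $k$. Except in \ref{gabber}, the prime $\ell$ may be equal to the characteristic of $k$ in this section.

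\begin{emp}\label{def-snc}
By an \emph{snc model} over $\cO_K$ we mean an integral regular scheme $\Y$, flat and projective over $\cO_K$, with the following properties. Its generic fiber $Y/K$ is smooth. Its special fiber is a divisor $\sum_{j=1}^mr_j\Gamma_j$, where the $\Gamma_j$ are distinct prime divisors. For every non-empty $S\subseteq\{1,\dots,m\}$, the scheme $\bigcap_{j\in S}\Gamma_j$ is smooth over $k$, and is empty or of pure codimension $|S|$ in $\Y$.
\end{emp}

\begin{emp}\label{gabber}
Assume that $\cO_K$ is excellent and Henselian, and that $\ell$ is invertible in $k$. Let $V$ be an integral projective $K$-scheme. {\em Then there exist a finite extension $K'/K$ of degree prime to $\ell$, an snc model $\Y$ over $\cO_{K'}$, and a generically finite surjective $K$-morphism $Y\to V$ of degree prime to $\ell$.}

To see this, apply Gabber's theorem (\cite{ILO}, Introduction, Th\'eor\`eme 3 (2), proved in Expos\'e X) to the closure of $V$ in a projective space over $\cO_K$. It provides $K'$ and a regular projective alteration of degree prime to $\ell$, with smooth generic fiber over $K'$. This alteration is either smooth over $\cO_{K'}$, or \'etale locally along its special fiber of the form
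$$\Spec\cO_{K'}[t_1,\dots,t_n,u_1^{\pm1},\dots,u_s^{\pm1}]/(t_1^{a_1}\cdots t_r^{a_r}u_1^{c_1}\cdots u_s^{c_s}-\pi'),$$
where $\pi'$ is a uniformizer of $\cO_{K'}$. Its reduced special fiber thus has normal crossings, with strata which are smooth over the residue field. Blowing up these strata in order of increasing dimension makes the crossings strict (\cite{dJ}, 2.4). This preserves both the generic fiber and the smoothness of the strata.
\end{emp}

The main result of this section is Part (b) of the following theorem. Note that it makes no assumption on the components whose multiplicity is divisible by $\ell$.

\begin{theorem}\label{shift}
Let $\Y$ be an snc model over $\cO_K$, and let $i\ge0$. Then $[Y/K]\in I_i$ in each of the following cases.
\begin{enumerate}[\rm (a)]
\item $H(\Gamma_j/k)\subseteq I_i$ for all $j$.
\item $i\ge1$, and $H(\Gamma_j/k)\subseteq I_{i-1}$ for all $j$ such that $\ell\nmid r_j$.
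\end{enumerate}
\end{theorem}

We need a formula for $[Y/K]$. It is a numerical form of the class of a normal crossings divisor in \cite{LM}, 3.1.

\begin{emp}\label{def-phi}
Let $\m$ be the ideal $(x_1,\dots,x_m)$ of $B[[x_1,\dots,x_m]]$. Substituting the nilpotent class $\xi(\cO_\Y(\Gamma_a)|_{\Gamma_j})$ for each $x_a$ in a power series $\alpha$ gives an element $\alpha|_{\Gamma_j}$ of $\CH(\Gamma_j)\otimes B$. There is a unique $B$-linear map $\varphi:\m\to B$ such that
$$\varphi(x_j\alpha)=\int_{\Gamma_j}\alpha|_{\Gamma_j}\qquad\text{for all $j$ and all $\alpha$.}$$
Indeed, this formula gives the value $0$ on all terms of degree greater than $\dim Y+1$. So it suffices to check that it is unambiguous on each monomial. If $a\ne j$, then by (\ref{divisor}) the two values proposed for $x_ax_j\alpha$ are both equal to $\int_{\Gamma_a\cap\Gamma_j}\alpha$.

Let $R:=\LL[[x_1,\dots,x_m]]$. By construction,
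\begin{equation}\label{phi-H}
\varphi(x_jR)\subseteq H(\Gamma_j/k)\subseteq\LL.
\end{equation}
Finally, let
$$s:=[r_1](x_1)\oplus\cdots\oplus[r_m](x_m)\in R\cap\m.$$
\end{emp}

\begin{proposition}\label{formula}
We have $\varphi(s\alpha)=0$ for all $\alpha\in\m$, and $\varphi(s)=[Y/K]$.
\end{proposition}

\begin{proof}
Let $\eta:=\sum_ar_a\lambda(x_a)$, so that $s=\beta(\eta)$. The class $\eta|_{\Gamma_j}$ is the first Chern class of the restriction of $\cO_\Y(\sum_ar_a\Gamma_a)$, and this line bundle is trivial. Hence $\varphi(\eta\m)=0$. Since $s\in\eta+\eta\m$, we obtain the first assertion, and also $\varphi(s)=\varphi(\eta)$. Let $N_j:=\cO_\Y(\Gamma_j)|_{\Gamma_j}$. The restriction of $\lambda(x_j)/x_j$ to $\Gamma_j$ is $P(N_j)^{-1}$. Therefore
\begin{equation}\label{sum}
\varphi(s)=\sum_jr_j\deg_k\big(P(T_{\Gamma_j})^{-1}P(N_j)^{-1}\big).
\end{equation}

Choose a closed immersion of $\Y$ into a projective space $\PP$ over $\cO_K$. It is a regular immersion, since both schemes are regular. Let $N$ be its normal bundle, and let $T:=T_{\PP/\cO_K}|_\Y-N$ in the Grothendieck group of vector bundles on $\Y$. Then $T|_Y=T_Y$. Computing the normal bundle of $\Gamma_j$ in $\PP$ first through $\Y$, and then through $\PP_k$, we find that
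$$N_j+N|_{\Gamma_j}=T_{\PP_k}|_{\Gamma_j}-T_{\Gamma_j}+1.$$
So $T|_{\Gamma_j}=T_{\Gamma_j}+N_j-1$, and the right-hand side of (\ref{sum}) is $\deg_k(P(T)^{-1}\cap[\Y_k])$. Specialization of cycles commutes with Chern classes and preserves degrees (\cite{Ful}, 20.3). This degree is therefore equal to $\deg_K(P(T_Y)^{-1})=[Y/K]$.
\end{proof}

\begin{emp}
\emph{Proof of Theorem \ref{shift}.} Since $s\in\sum_jx_jR$, Part (a) follows from \ref{formula} and (\ref{phi-H}).

For (b), let $A:=\LL/I_{i-1}$, and let $\bar\varphi:R\cap\m\to A$ be the reduction of $\varphi$. Let $\mathfrak a$ be the ideal of $R$ generated by the $x_j$ with $\ell\nmid r_j$. By hypothesis, $\bar\varphi(\mathfrak a)=0$. Let
$$y:=\beta\Big(\sum_{\ell\mid r_j}\frac{r_j}{\ell}\,\lambda(x_j)\Big)\in R\cap\m.$$
Then $s\equiv[\ell](y)\pmod{\mathfrak a}$. Let $w:=\ell^{i-1}$. By \ref{lazard} (2), the image of $[\ell](x)$ in $A[[x]]$ has the form $v_{i-1}x^w+\sum_{n>w}a_nx^n$. For $n\ge1$, set $c_n:=\bar\varphi(y^n)$. Then $c_n=0$ for $n>\dim Y+1$, and for every $t\ge0$ we have
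\begin{equation}\label{recursion}
\bar\varphi(sy^t)=v_{i-1}c_{w+t}+\sum_{n>w}a_nc_{n+t}.
\end{equation}
When $t\ge1$, the left-hand side vanishes by \ref{formula}. Since $A$ is a domain in which $v_{i-1}\neq0$, descending induction on $t$ shows that $c_{w+t}=0$ for all $t\ge1$. The case $t=0$ of (\ref{recursion}) now says that the image of $[Y/K]$ in $A$ is $v_{i-1}c_w$. Hence $[Y/K]\in I_{i-1}+(v_{i-1})=I_i$. \qed
\end{emp}

This use of the series $[\ell](x)$ is modeled on the study of group actions without fixed points in \cite{CF} and \cite{tD}. Working modulo the classes of varieties without points of degree prime to $\ell$ is in the spirit of Vishik's isotropic theories \cite{Vis}.

\begin{example}
Let $\ell=2$, and let $k$ be finite of odd characteristic. Let $Y$ be the conic $X_0^2-uX_1^2=\pi X_2^2$, where $u$ is a unit which is not a square. Blowing up the singular point of the special fiber gives an snc model with two components. The component $\Gamma_1$ is a line over $k(\sqrt u)$ with $r_1=1$, so $H(\Gamma_1/k)\subseteq I_1$. The component $\Gamma_2$ is a line over $k$ with $r_2=2$ and self-intersection $-1$. In the above proof with $i=2$, we have $y=x_2$ and $c_2=-1$. Indeed, $[Y]=-2b_1=-v_1$ lies in $I_2$ and not in $I_1$.
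\end{example}

\section{A transfer theorem}\label{sec-transfer}

\begin{definition}\label{def-L}
Let $F$ be a field of characteristic different from $\ell$, and let $M_q(F):=K^M_q(F)/\ell$. For a projective $F$-scheme $Z$, let $N_q(Z/F)$ be the sum of the images of the norm maps $M_q(F(z))\to M_q(F)$, taken over all closed points $z\in Z$. In particular, $N_0(Z/F)\ne M_0(F)=\ZZ/\ell$ if and only if $\ell$ divides the degree of every closed point of $Z$.

For $i,q\ge0$, we say that $F$ \emph{has property $L_i^q$} if $J(Z/F)\subseteq I_i\Lambda$ for every projective $F$-scheme $Z$ such that $N_q(Z/F)\ne M_q(F)$. By convention, $L_{-1}^q$ means that $M_q(F)=0$, and $L_i^{-1}$ always holds.
\end{definition}

\begin{emp}\label{milnor}
Let $\cO_K$ be an excellent Henselian discrete valuation ring, with $\ell$ invertible in its residue field $k$. Set $M_{-1}(k):=0$. The units congruent to $1$ are $\ell$-th powers, so there is an exact sequence (\cite{GS}, 7.1.7)
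$$0\longrightarrow M_q(k)\stackrel{\iota}{\longrightarrow}M_q(K)\stackrel{\partial}{\longrightarrow}M_{q-1}(k)\longrightarrow0.$$
Here $\iota$ lifts the entries of a symbol to units, and $\partial(\{\pi\}\cdot\iota(\alpha))=\alpha$.

Let $E/K$ be a finite extension, with ramification index $e$ and residue field $\kappa$. Then $\cO_E$ is finite over $\cO_K$, so $[E:K]=e[\kappa:k]$. We have
\begin{equation}\label{norms}
\partial\circ N_{E/K}=N_{\kappa/k}\circ\partial,\qquad N_{E/K}\circ\iota=e\cdot\iota\circ N_{\kappa/k}.
\end{equation}
The first formula is \cite{GS}, 7.4.3. It shows that $N_{E/K}(\iota\alpha)=\iota(\gamma)$ for some $\gamma$. The projection formula then gives $\gamma=\partial N_{E/K}(\{\pi\}\cdot\iota\alpha)=eN_{\kappa/k}(\alpha)$, which is the second formula.
\end{emp}

\begin{theorem}\label{transfer}
Let $K$ and $k$ be as in {\rm\ref{milnor}}, and let $i,q\ge0$. If $k$ has properties $L_{i-1}^q$ and $L_i^{q-1}$, then $K$ has property $L_i^q$.
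\end{theorem}

\begin{proof}
Let $Z/K$ be projective with $N_q(Z/K)\ne M_q(K)$. Choose a non-zero homomorphism $\chi:M_q(K)\to\ZZ/\ell$ which vanishes on $N_q(Z/K)$.

Let $V$ be an integral closed subscheme of $Z$, and choose $K'$, $\Y$ and $Y\to V$ as in \ref{gabber}. Let $Y_V:=Y\times_{K'}K'^{\perf}$. This scheme is integral, and it is smooth and projective over $K^\perf$. The degrees of $Y_V\to V^\flat$ and of $Y\to V$ agree up to a power of the characteristic exponent of $K$, so the former is prime to $\ell$. The class $[Y_V/K^\perf]$ is a multiple of $[Y/K']$. In view of Proposition \ref{degree-formula}, it suffices to show that $[Y/K']\in I_i$.

Let $k'$ be the residue field of $K'$, and let $\sum_jr_j\Gamma_j$ be the special fiber of $\Y$ over $\cO_{K'}$. Both $[k':k]$ and the ramification index of $K'/K$ are prime to $\ell$. Let $z$ be any closed point of $\Gamma_j$. By Lemma \ref{lift} below, $Y$ has a closed point whose field $E$ has residue field $k(z)$, and whose ramification index $e$ over $K$ is prime to $\ell$ if $r_j$ is. Since $Z(E)\ne\emptyset$, we have
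\begin{equation}\label{killed}
\chi\circ N_{E/K}=0.
\end{equation}

\emph{Suppose first that $\chi\circ\iota\ne0$.} Then $M_q(k)\ne0$, so $i\ge1$ by our convention on $L_{-1}^q$. Let $j$ be such that $\ell\nmid r_j$. By (\ref{killed}) and the second formula in (\ref{norms}), the map $\chi\circ\iota$ vanishes on the norms from $k(z)$, for every closed point $z\in\Gamma_j$. Hence $N_q(\Gamma_j/k)\ne M_q(k)$. Property $L_{i-1}^q$ and Corollary \ref{H-in-J} give
$$H(\Gamma_j/k')\subseteq J(\Gamma_j/k)\cap\LL\subseteq I_{i-1}.$$
Theorem \ref{shift} (b) shows that $[Y/K']\in I_i$.

\emph{Suppose now that $\chi\circ\iota=0$.} Then $q\ge1$, and $\chi=\chi'\circ\partial$ for a non-zero homomorphism $\chi':M_{q-1}(k)\to\ZZ/\ell$. The map $\partial:M_q(E)\to M_{q-1}(k(z))$ is surjective. So (\ref{killed}) and the first formula in (\ref{norms}) show that $\chi'$ vanishes on $N_{q-1}(\Gamma_j/k)$, for every $j$. Property $L_i^{q-1}$ and Corollary \ref{H-in-J} give $H(\Gamma_j/k')\subseteq I_i$ for all $j$. We conclude using Theorem \ref{shift} (a).
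\end{proof}

The following lemma is a variant of a lifting result of Gabber, Liu and Lorenzini (\cite{GLL}, Proposition 8.4 (3)). It controls the ramification index modulo $\ell$, also at the points where several components meet.

\begin{lemma}\label{lift}
Let $\cO_K$ be a Henselian discrete valuation ring, and let $\ell$ be any prime. Let $\Y$ be an snc model over $\cO_K$, and let $z$ be a closed point of $\Gamma_j$. Then there is a closed point of $Y$ whose closure in $\Y$ is the spectrum of a discrete valuation ring, finite over $\cO_K$, with residue field $k(z)$ and with ramification index congruent to $r_j$ modulo $\ell$.
\end{lemma}

\begin{proof}
Renumber so that $j=1$, and so that $\Gamma_1,\dots,\Gamma_a$ are the components through $z$. The ring $\cO_{\Y,z}$ has a regular system of parameters $t_1,\dots,t_d$ such that $\pi=ut_1^{r_1}\cdots t_a^{r_a}$, with $u$ a unit. The quotient
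$$D:=\cO_{\Y,z}/(t_2-t_1^\ell,\dots,t_a-t_1^\ell,t_{a+1},\dots,t_d)$$
is a discrete valuation ring with uniformizer $t_1$ and residue field $k(z)$. In this ring, $\pi$ has valuation $r_1+\ell(r_2+\cdots+r_a)$.

Let $C$ be the closure of $\Spec D$ in $\Y$. It is integral, and it is flat and proper over $\cO_K$. So its special fiber is equidimensional. This fiber has $z$ as an isolated point, and therefore $C$ is finite over $\cO_K$. As $\cO_K$ is Henselian, $C$ is local, and thus $C=\Spec D$.
\end{proof}

\section{Higher local fields}\label{sec-local}

\begin{emp}\label{def-local}
We call $K$ an \emph{$n$-local field} if there are fields $K=K_n,K_{n-1},\dots,K_0$ with the following properties. Each $K_j$ with $j\ge1$ is complete for a discrete valuation with residue field $K_{j-1}$, and $K_0$ is finite or algebraically closed. We set $h:=n+1$ in the first case and $h:=n$ in the second. A finite extension of $K$ is again $n$-local, with the same $h$.

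For $0\le q\le n$, composing $q$ residue maps gives a surjective homomorphism
$$\rho_q:M_q(K)\longrightarrow M_0(K_{n-q})=\ZZ/\ell.$$
\end{emp}

\begin{proposition}\label{local-L}
Let $K$ be $n$-local, and let $\ell$ be invertible in $K_0$. Then $M_q(K)=0$ for $q>h$, and $K$ has property $L_i^q$ whenever $i+q\ge h$.
\end{proposition}

\begin{proof}
Since $L_i^q$ implies $L_{i+1}^q$, it suffices in the second assertion to treat the case $i+q=h$. Assume first that $n=0$. If $K$ is algebraically closed, then $K^M_q(K)$ is divisible for $q\ge1$, and $L_0^0$ holds because every non-empty $Z$ has a rational point. If $K$ is finite, then $K^M_q(K)=0$ for $q\ge2$. Property $L_0^1$ holds because norms between finite fields are surjective, and $L_1^0$ follows from \ref{finite-fields}.

Now let $n\ge1$. Complete discrete valuation rings are excellent and Henselian. So the two assertions follow by induction from the exact sequence in \ref{milnor} and from Theorem \ref{transfer}.
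\end{proof}

\begin{theorem}\label{main}
Let $K$ be $n$-local with $n\ge1$, and let $\ell$ be invertible in $K_0$.
\begin{enumerate}[\rm (a)]
\item The classes of the smooth projective $K$-varieties whose index is divisible by $\ell$ generate the subgroup $I_h$ of $\LL$.
\item More generally, for $0\le q\le h$, the classes of the smooth projective $K$-varieties $X$ with $N_q(X/K)\ne M_q(K)$ generate the subgroup $I_{h-q}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is the case $q=0$ of (b). Let $i:=h-q$, and let $G$ be the subgroup generated by the classes in (b). If $X$ is as in (b), then $[X]\in J(X/K)\cap\LL\subseteq I_i$ by Proposition \ref{local-L}. So $G\subseteq I_i$.

For any smooth projective $W$, we have $N_q(X\times W/K)\subseteq N_q(X/K)$. Hence $G$ is an ideal. We may assume that $i\ge1$, so that $q\le n$. It suffices to find, for each $j<i$, an element of $G$ which is congruent to $v_j$ modulo $I_j$.

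Apply Lemma \ref{sharp} below with $d=\ell$. It gives a Zariski dense set of forms $g$ of degree $\ell$ in $\ell^i$ variables such that $N_q(V(g)/K)\ne M_q(K)$. We have $\ell^j+1\le\ell^i$. By density, we can choose $g$ so that its restriction to the first $\ell^j+1$ variables defines a smooth hypersurface $X_j\subset\PP^{\ell^j}$. Then $[X_j]\in G$. Write $[\ell](x)=\sum_ma_mx^m$. By (\ref{divisor}) and \ref{lazard} (2),
$$[X_j]=\int_{\PP^{\ell^j}}\xi(\cO(\ell))=\sum_{m=1}^{\ell^j}a_m[\PP^{\ell^j-m}]\equiv v_j\pmod{I_j}.\qedhere$$
\end{proof}

The forms in our next lemma are perturbations of the classical normic forms.

\begin{lemma}\label{sharp}
Let $K$ be $n$-local, and let $\ell$ be invertible in $K_0$. Let $d$ be a power of $\ell$, and let $0\le q\le n$. There exists a form $g$ over $K$, of degree $d$ in $d^{h-q}$ variables, such that $\rho_q$ vanishes on $N_q(V(g)/K)$. If $n\ge1$, such forms are Zariski dense in the space of all forms of degree $d$ in these variables.
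\end{lemma}

\begin{proof}
When $n=0$, take $g=X^d$ if $K$ is algebraically closed, and the norm form of the extension of degree $d$ if $K$ is finite. We proceed by induction on $n$. Let $\pi$ be a uniformizer of $K$, and write $\tilde f$ for a lift to $\cO_K$ of a form $f$ over $K_{n-1}$. Below, $g'$ is an arbitrary form of degree $d$ with coefficients in $\cO_K$; this gives the density.

Suppose that $q=0$. Let $f$ be a form over $K_{n-1}$, in $d^{h-1}$ variables, with no non-trivial zero in any extension of degree prime to $\ell$. Take $d$ disjoint sets of variables $\mathbf x_0,\dots,\mathbf x_{d-1}$, and let
$$g:=\sum_{a=0}^{d-1}\pi^a\tilde f(\mathbf x_a)+\pi^dg'.$$
Let $E/K$ have degree prime to $\ell$, with normalized valuation $\nu$. Both its ramification index $e$ and its residue degree are prime to $\ell$. Evaluate $g$ at a vector over $\cO_E$ with at least one unit coordinate. If $\mathbf x_a\ne0$, then the term of index $a$ has valuation $ae+d\nu(\mathbf x_a)$, where $\nu(\mathbf x_a)$ is the least valuation of a coordinate of $\mathbf x_a$. These valuations are distinct modulo $d$, and one of them is less than $de$. So $g$ does not vanish at this vector.

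Suppose that $q\ge1$. Let $f$ be a form given by the lemma for $K_{n-1}$ and $q-1$. It has $d^{h-q}$ variables. Let $g:=\tilde f+\pi g'$. A point of $V(g)$ over a finite extension $E$ reduces to a point of $V(f)$ over the residue field of $E$. So $\partial$ maps $N_q(V(g)/K)$ into $N_{q-1}(V(f)/K_{n-1})$ by (\ref{norms}). Since $\rho_q=\rho_{q-1}\circ\partial$, the lemma follows.
\end{proof}

For $X$ of pure dimension $m$, let $s_m(X)$ be the degree of the sum of the $m$-th powers of the Chern roots of $T_X$.

\begin{corollary}\label{s-number}
Let $K$ and $\ell$ be as in {\rm\ref{main}}. Let $X/K$ be smooth and projective of pure dimension $m=\ell^j-1$, with $j\ge h$. If $\ell^2$ does not divide $s_m(X)$, then $X$ has a closed point of degree prime to $\ell$.
\end{corollary}

\begin{proof}
The coefficient of $b_m$ in $[X]$ is $-s_m(X)$. The coefficient of $b_m$ vanishes on any product of two elements of positive degree. Its value on $x\oplus y$ is $(x+y)^{m+1}-x^{m+1}-y^{m+1}$, which is divisible by $\ell$. So this coefficient is divisible by $\ell$ on all of $\LL$. Since $v_1,\dots,v_{h-1}$ have degrees strictly between $0$ and $m$, it is divisible by $\ell^2$ on $I_h$. Thus $[X]\notin I_h$, and Theorem \ref{main} applies.
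\end{proof}

\begin{example}\label{threefolds}
Let $K$ be a $p$-adic field with $p$ odd, and let $X/K$ be a smooth projective threefold. We have $s_3=c_1^3-3c_1c_2+3c_3$ and $c_1c_2=24\chi(\cO_X)$. So \emph{$\delta(X/K)$ is odd whenever $c_1^3\not\equiv c_3\pmod4$}. This applies to every Calabi--Yau threefold whose Euler number is congruent to $2$ modulo $4$. It also applies to every form of a prime Fano threefold of genus $9$. There $c_1^3=16$ and $c_3=-2$, so that $\delta(X/K)=1$.

The hypothesis on $K$ cannot be replaced by a bound on its cohomological dimension. A smooth quadric threefold has $c_1^3=54$ and $c_3=4$. Merkurjev \cite{Mer91} constructed fields of cohomological dimension $2$ over which such a quadric has no rational point, and hence has index $2$ by Springer's Theorem.
\end{example}

\begin{remark}\label{actions}
Theorem \ref{main} implies the fixed point theorem recalled in the introduction, for smooth projective complex varieties. Let $G$ be an abelian $\ell$-group of rank $n\geq 1$ which acts on such a variety $W$ without fixed points. Let $K:=\mathbb C((t_1))\cdots((t_n))$. Adjoining roots of the $t_j$ gives a Galois extension $K'/K$ with group $G$. Let $X/K$ be the corresponding twist of $W_K$.

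A point of $X$ over an extension $E$ of degree prime to $\ell$ would give a $G$-equivariant morphism $\Spec(K'E)\to W$. The rank $n$ valuation of $K'E$ is $G$-invariant and has residue field $\mathbb C$, so its center on $W$ would be a fixed point. Hence $\ell$ divides $\delta(X/K)$, and $[W]=[X]\in I_n$.
\end{remark}

We close this section with what our method gives at the residue characteristic.

\begin{proposition}\label{at-p}
Let $K$ be a local field with finite residue field $k$ of characteristic $p$, and let $\ell=p$. Let $Y/K$ be the generic fiber of an snc model. If $p$ divides $\delta(Y/K)$, then $[Y]\in I_2=(p,v_1)$.
\end{proposition}

\begin{proof}
Suppose that $p\nmid r_j$, and let $z\in\Gamma_j$ be a closed point. By Lemma \ref{lift}, $Y$ has a closed point of degree $e[k(z):k]$ with $p\nmid e$. Hence $p$ divides $\delta(\Gamma_j/k)$, and $H(\Gamma_j/k)\subseteq I_1$ by \ref{finite-fields}. Now apply Theorem \ref{shift} (b).
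\end{proof}

\section{The conjecture of Kato and Kuzumaki}\label{sec-KK}

Let $K$ be an $n$-local field, let $h$ be as in \ref{def-local}, and let $p$ be the characteristic exponent of $K_0$.

\begin{theorem}\label{forms}
Let $\ell\ne p$ be prime, and let $i,q\ge0$ with $i+q\ge h$. Let $Z\subseteq\PP^N_K$ be defined by forms of positive degrees $d_1,\dots,d_r$ such that
$$\sum_{j=1}^r(d_j)_\ell^{\,i}\le N.$$
Then $N_q(Z/K)=M_q(K)$. When $i\ge1$ and $i+q=h$, this bound on $N$ is optimal for every choice of $d_1,\dots,d_r$.
\end{theorem}

\begin{proof}
By Proposition \ref{J-forms}, we have $J(Z/K)\not\subseteq I_i\Lambda$. By Proposition \ref{local-L}, the field $K$ has property $L_i^q$. This proves the first assertion.

For the second, note that $q\le n$. Write $d_j=(d_j)_\ell\,m_j$. Let $g_j$ be a form of degree $(d_j)_\ell$ in $(d_j)_\ell^{\,i}$ variables, given by Lemma \ref{sharp}. Take these forms in disjoint sets of variables, and let $Z$ be defined by $g_1^{m_1},\dots,g_r^{m_r}$. Then $Z\subseteq\PP^N_K$ with $N=\sum_j(d_j)_\ell^{\,i}-1$. A point of $Z$ over a field $E$ gives a point over $E$ of some $V(g_j)$. So the surjective map $\rho_q$ vanishes on $N_q(Z/K)$.
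\end{proof}

We say that $K$ has property $C_i^q$ \emph{at $\ell$} if $N_q(Z/K')=M_q(K')$ for every finite extension $K'/K$ and every hypersurface $Z\subset\PP^N_{K'}$ of degree $d$ with $d^i\le N$.

\begin{corollary}\label{KK}
Let $i,q\ge0$.
\begin{enumerate}[\rm (a)]
\item For every prime $\ell\ne p$, the field $K$ has property $C_i^q$ at $\ell$ if and only if $i+q\ge h$.
\item Let $i+q\ge h$, and let $Z\subset\PP^N_K$ be a hypersurface of degree $d$ with $d^i\le N$. Then the quotient of $K^M_q(K)$ by the norms from the closed points of $Z$ is killed by a power of $p$. It is trivial when $d$ is prime to $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) If $i+q\ge h$, apply Theorem \ref{forms} to the finite extensions of $K$. If $i+q<h$, then $q\le n$, and Lemma \ref{sharp} gives a hypersurface $Z$ of degree $\ell$ in $\PP^N_K$ with $N=\ell^{h-q}-1\ge\ell^i$ and $N_q(Z/K)\ne M_q(K)$.

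(b) Intersecting $Z$ with a line shows that $\delta(Z/K)$ divides $d$. By the projection formula, the quotient is therefore killed by $d$. By (a), it is $\ell$-divisible for every prime $\ell\ne p$, so its $\ell$-primary part is trivial for all such $\ell$.
\end{proof}

\end{document}
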